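\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{convention}[lemma]{Convention}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ko}{\mathbf k}
\newcommand{\cC}{\mathscr C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\D}{\mathscr D}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\KR}{\mathbb A}
\newcommand{\Refl}{\mathscr S}
\newcommand{\de}{\mathfrak d}
\newcommand{\sP}{\mathsf P}
\newcommand{\sG}{\mathsf G}
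\newcommand{\bb}{\mathsf b}
\newcommand{\Gar}{\mathsf w_0}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\QGr}{\operatorname{QGr}}

\title[Twisted Coxeter elements and exceptional collections]{Twisted Coxeter elements, Kirillov--Reshetikhin algebras and exceptional collections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{twisted Coxeter elements, folded AR-quivers, duality data, Kirillov--Reshetikhin modules, Yangians, cominuscule varieties, exceptional collections}
\subjclass[2020]{17B37, 14F08, 14A22, 14M17}

\begin{document}

\begin{abstract}
Let $\Delta$ be the simply-laced Dynkin diagram which folds to that of a simple Lie algebra $\g$. We prove that the Artin group of $\Delta$ acts on a family of full strong exceptional collections of vector bundles on each cominuscule variety $G/P$. Every nonzero Hom space in these collections is a simple module over the Yangian of $\g$. Mutations realize the reflections of duality data, and a twisted Coxeter element gives the twist by $\cO(1)$. More generally, for every minuscule vertex of $\Delta$, we determine the derived category of the noncommutative projective scheme defined by the corresponding Kirillov--Reshetikhin modules. This covers every node in type $B$ and the adjoint nodes in types $F_4$ and $G_2$.
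\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra. The finite-dimensional modules over the quantum loop algebra $U_q(L\g)$ are governed by a simply-laced Dynkin diagram $\Delta$ with an automorphism $\sigma$, whose folding is the diagram of $\g$. Twisted Coxeter elements of $\Delta$ appeared in the work of Chari--Pressley on Dorey's rule \cite{CP96}. For $\g$ of type $B_{n+1}$, where $\Delta$ is of type $A_{2n+1}$, Oh--Suh \cite{OS} built folded AR-quivers from them, and read both Dorey's rule and the denominator formulas off these quivers. The theory now exists in all types \cite{FO}. It has been lifted to functors from quiver Hecke algebras of type $\Delta$ \cite{KKK,KO}. These functors depend on a \emph{duality datum}, and Kashiwara--Kim--Oh--Park \cite{KKOP2} introduced \emph{reflections} of such data. When $\g$ is not simply laced, $\Delta$ is the diagram of a larger Lie algebra, and one would like a geometric object attached to $\g$ itself on which $\Delta$ can be seen.

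On the other hand, let $X=G/P$ be a cominuscule variety, that is, an irreducible compact Hermitian symmetric space. The rank of $K_0(X)$ is the number of weights of a minuscule representation of $\Delta$. It is $2n+2$ for the quadric $Q^{2n+1}$, where $\Delta=A_{2n+1}$. It is $2^n$ for the Lagrangian Grassmannian $LG(n,2n)$, where $\Delta=D_{n+1}$.

In this paper we show that the derived category of $X$ is such an object. Let $\sP$ be the poset of these weights. We attach to each element of the Artin group of $\Delta$ a full strong exceptional collection $(E_\mu)_{\mu\in\sP}$ of vector bundles on $X$, with the following properties (Theorem \ref{thm:classical}):
\begin{enumerate}
\item[(i)] for $\mu\le\nu$, the space $\Hom(E_\mu,E_\nu)$ is a \emph{simple} module over the Yangian $Y(\g)$, and compositions are surjective $Y(\g)$-homomorphisms;
\item[(ii)] the modules attached to the edges of $\sP$ come from a duality datum, and its reflections are mutations of the collection;
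\item[(iii)] the twist by $\cO(1)$ is the braid given by one period of a twisted Coxeter word.
\end{enumerate}
The results can be arranged in the following dictionary:
\begin{equation*}
\begin{array}{ccc}
\text{duality datum}&\longleftrightarrow&\text{exceptional collection on }X\\
\text{reflection}&\longleftrightarrow&\text{mutation}\\
\text{vertex of a folded AR-quiver}&\longleftrightarrow&\text{Hom space of a mutated pair}\\
\text{Kirillov--Reshetikhin module}&\longleftrightarrow&\Hom(\cO(a),\cO(b))\\
\text{shift of spectral parameters}&\longleftrightarrow&-\otimes\cO(1).
\end{array}
\end{equation*}
Thus (i) is a Borel--Weil type realization of an infinite family of simple modules, which are in general reducible over $\g$.

The construction starts on the quantum side, where it gives more. The Kirillov--Reshetikhin (KR) modules at a node of $\g$ form an algebra $\KR$, and hence define a noncommutative projective scheme. Suppose that the node comes from a minuscule vertex of $\Delta$. We prove that this scheme is derived equivalent to an explicit finite-dimensional algebra of finite global dimension, built from the quiver Hecke algebra of type $\Delta$ (Theorem \ref{thm:quantum}). The cases are listed below, with nodes numbered as in Bourbaki. Those in the second block are not cominuscule.
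\[
\begin{array}{c|c|c|c|l}
\g&\text{node}&\Delta&|\sP|&X\\ \hline
A_n&k&A_n&\binom{n+1}{k}&\Gr(k,n+1)\\
B_{n+1}&1&A_{2n+1}&2n+2&Q^{2n+1}\\
C_n&n&D_{n+1}&2^n&LG(n,2n)\\
D_n&1&D_n&2n&Q^{2n-2}\\
D_n&n-1,\ n&D_n&2^{n-1}&\text{spinor variety}\\
E_6&1,\ 6&E_6&27&\text{Cayley plane}\\
E_7&7&E_7&56&\text{Freudenthal variety}\\ \hline
B_{n+1}&2\le k\le n+1&A_{2n+1}&\binom{2n+2}{k}&\\
C_n&1&D_{n+1}&2n+2&\\
F_4&\text{adjoint}&E_6&27&\\
G_2&\text{adjoint}&D_4&8&
\end{array}
\]
We prove nothing about the other nodes, and in particular nothing in type $E_8$.

Let us recall the closest earlier work. Full exceptional collections are known on Grassmannians and quadrics \cite{Ka}, on the Cayley plane \cite{FM}, on Lagrangian Grassmannians \cite{KP,Fo}, and on all $G/P$ \cite{SvdK}. We use none of these results in the proofs. Our point is the module structure and the role of $\Delta$. That $Y(\g)$ acts on each $H^0(X,\cO(m))$ goes back to Drinfeld. The Hom spaces in Kapranov's collection on a Grassmannian are skew Schur modules, which are known to be simple Yangian modules \cite{NT}. Viewing a Gram matrix as an element of a unipotent group is suggested by the theory of Stokes matrices \cite{GH,LT}. The $\Z$-algebras of helices come from \cite{BP}, and our recovery of a derived category from a sequence of objects is in the spirit of \cite{Po,Mi}. The representation-theoretic input is the work of Kashiwara--Kim--Oh--Park, which we recall in Section \ref{sec:data}.

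In Sections \ref{sec:poset} and \ref{sec:mutation} we first build an algebra out of homogeneous quiver Hecke modules, and show that mutating its projective modules reflects the duality datum. Secondly, in Section \ref{sec:KR}, we mutate along a twisted Coxeter word and find the KR algebra. The last section passes to the Yangian and to $X$.

\section{Duality data and twisted Coxeter elements}\label{sec:data}

If $\g$ is simply laced, $\Delta$ is its Dynkin diagram and $\sigma=\mathrm{id}$. For $\g$ of type $B_{n+1}$, $C_n$, $F_4$, $G_2$, the diagram $\Delta$ is of type $A_{2n+1}$, $D_{n+1}$, $E_6$, $D_4$, and $\sigma$ has order $2,2,2,3$. Let $r$ be the order of $\sigma$ and $J$ the vertex set of $\Delta$. The $\sigma$-orbit $\bar\jmath$ of $j\in J$ is a node of $\g$, which is long exactly when the orbit has $r$ elements.

The symbols $\alpha_j,h_j,e_j,f_j,W,w_0,N^-$ refer to the simply connected group of type $\Delta$. We put $y_j(t)=\exp(tf_j)$ and $\bar s_j=\exp(-e_j)\exp(f_j)\exp(-e_j)$. Let $\Br$ be the Artin group of $\Delta$, with generators $\bb_j$, and let $\Gar$ be the positive lift of $w_0$. The positive lift of every element of $W$ is a left divisor of $\Gar$. Conjugation by $\Gar$ preserves positive braids, and every braid has the form $\Gar^{-e}b$ with $b$ positive.

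\begin{convention}
Let $\cC$ be the Hernandez--Leclerc category of finite-dimensional $U_q(L\g)$-modules over $\ko=\overline{\C(q)}$. The roots of the Drinfeld polynomials of its simple objects are powers of $q$. Its Grothendieck ring $K$ is commutative. We write $\D^{\pm1}$ for the two duals, with evaluations $M\otimes\D M\to\mathbf 1$ and $\D^{-1}M\otimes M\to\mathbf 1$. The head of $M\otimes N$ is denoted by $M\nabla N$. A simple module $L$ is \emph{real} if $L\otimes L$ is simple.
\end{convention}

For simple modules $M$ and $N$, let $\de(M,N)\in\Z_{\ge0}$ be the invariant defined in \cite{KKOP1} by the poles of $R$-matrices. It is symmetric and invariant under $\D$.

\begin{theorem}[{\cite{KKKO}, \cite[\S\S3--4]{KKOP1}}]\label{thm:R}
Let $L,M,N$ be simple modules.
\begin{enumerate}
\item If $S$ is a simple subquotient of $M\otimes N$, then $\de(L,S)\le\de(L,M)+\de(L,N)$. Equality holds if $M\otimes N$ is simple.
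\item If $L$ is real, then $L\otimes M$ and $M\otimes L$ have simple heads, each occurring once as a composition factor. If moreover $\de(L,M)\le1$, these products have length at most $2$.
\end{enumerate}
\end{theorem}

\begin{definition}[\cite{KKOP2}]
A \emph{(strong) duality datum} is a family $\DD=(L_j)_{j\in J}$ of real simple modules such that
\[
\de(L_j,\D^mL_k)=\begin{cases}1&\text{if $j=k$ and $m=\pm1$, or if $j,k$ are adjacent and $m=0$,}\\0&\text{otherwise.}\end{cases}
\]
Its \emph{reflection} $\Refl_k\DD$ replaces $L_k$ by $\D L_k$, replaces $L_j$ by $L_k\nabla L_j$ for $j$ adjacent to $k$, and keeps the other members.
\end{definition}

Let $R$ be the symmetric quiver Hecke algebra of type $\Delta$. We send a finite-dimensional graded $R$-module $M$ to the functional
\[
f_{j_1}\cdots f_{j_t}\longmapsto\dim e(j_1,\dots,j_t)M .
\]
This identifies the rational Grothendieck ring of such modules, with the grading forgotten, with $\Q[N^-]$.

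Let $(k_1,\dots,k_\ell)$ be a reduced word of $w_0$, and put $\bar w_a=\bar s_{k_1}\cdots\bar s_{k_a}$. The class of the $a$-th \emph{cuspidal} $R$-module is the minor
\begin{equation}\label{eq:minor}
g\longmapsto\langle(\bar w_av)^*,\,g\,\bar w_{a-1}v\rangle,
\end{equation}
where $v$ is a highest weight vector of the fundamental representation at $k_a$.

\begin{theorem}[{\cite{KKK}, \cite[\S\S4--5]{KKOP2}}]\label{thm:F}
Let $\DD$ be a duality datum.
\begin{enumerate}
\item There is an exact monoidal functor $\cF_\DD$ from finite-dimensional graded $R$-modules to $\cC$. It sends the one-dimensional module $L(j)$ to $L_j$, and simple modules to simple modules.
\item If $M$ is simple, $\de(\D L_k,\cF_\DD(M))$ is the largest number of letters $k$ with which a word of $M$ begins.
\item $\Refl_k$ is a bijection of the set of duality data.
\item Let $C_1,\dots,C_\ell$ be the images under $\cF_\DD$ of the cuspidal modules for $(k_1,\dots,k_\ell)$, and let $k=k_1$, so that $C_1=L_k$. Then the corresponding modules for $\Refl_k\DD$ and the word $(k_2,\dots,k_\ell,k^*)$ are $C_2,\dots,C_\ell,\D C_1$. Here $\alpha_{k^*}=-w_0\alpha_k$.
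\end{enumerate}
\end{theorem}

Next we recall the data which come from (twisted) adapted classes. Choose a twisted Coxeter element $c\sigma$ attached to a $Q$-datum \cite{FO}, so that the word $c$ contains one letter from each $\sigma$-orbit. Let $(j_n)_{n\in\Z}$ be the periodic sequence with period
\[
(j_1,\dots,j_p)=c\,c^{\sigma}\cdots c^{\sigma^{r-1}} .
\]
A vertex whose orbit has $r$ elements occurs once in each period. In type $B_{n+1}$ one may take $c=(1,\dots,n+1)$, which gives the word studied in \cite{OS}. Let $\tau$ be the shift of spectral parameters by $q^{2r}$.

\begin{theorem}[{\cite{FO}, \cite[\S6]{KKOP2}, \cite[\S6]{KKOP3}}]\label{thm:Q}
There are duality data $\DD_n$ $(n\in\Z)$ with $\DD_n=\Refl_{j_n}\DD_{n-1}$ and $\DD_{n+p}=\tau\DD_n$, such that the following hold.
\begin{enumerate}
\item The $j_n$-th member $S_n$ of $\DD_{n-1}$ is a fundamental module at the node $\bar\jmath_n$. These are the modules placed at the vertices of the folded AR-quivers.
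\item If $n_1<\dots<n_m$ are consecutive positions of a letter $j$, then $S_{n_m}\otimes\cdots\otimes S_{n_1}$ has a simple head. It is a KR module whose highest weight is $m$ times the fundamental weight at $\bar\jmath$.
\item There is $N$ such that $\Gar$ is a left divisor of $\bb_{j_{n+1}}\cdots\bb_{j_{n+N}}$ for every $n$.
\end{enumerate}
\end{theorem}

\section{Minuscule posets and Gram matrices}\label{sec:poset}

Fix a vertex $\imath\in J$ whose fundamental weight $\varpi$ is minuscule, and put $\sP=W\varpi$. For $k\in J$, a \emph{$k$-pair} is a pair $(\mu^+,\mu^-)$ in $\sP$ with $\langle h_k,\mu^\pm\rangle=\pm1$ and $\mu^-=\mu^+-\alpha_k$. We order $\sP$ by declaring $\mu^+<\mu^-$ to be a covering relation with label $k$. Thus $\varpi$ is the least element. The minuscule representation has a basis $(v_\mu)$ with $f_kv_{\mu^+}=v_{\mu^-}$.

The label sequences of the saturated chains from $\mu$ to $\nu$ form one commutation class \cite{St}. They contain no factor $kk$ or $kjk$, because $\langle h_k,-\rangle$ only takes the values $0,\pm1$.

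\begin{lemma}\label{lem:lift}
Let $(\mu^+,\mu^-)$ be a $k$-pair. If $\mu^+\le\nu$ and $\langle h_k,\nu\rangle\le0$, then $\mu^-\le\nu$.
\end{lemma}

\begin{proof}
Only the label $k$ decreases $\langle h_k,-\rangle$, so it occurs in a saturated chain from $\mu^+$ to $\nu$. No earlier label is adjacent to $k$, since that would produce the value $2$. Hence $k$ can be moved to the start of the chain.
\end{proof}

For $\mu\le\nu$, let $N(\mu,\nu)$ be the homogeneous simple $R$-module of Kleshchev--Ram \cite{KlR} attached to the interval $[\mu,\nu]$. It has a basis indexed by the saturated chains, and the word of a chain is its sequence of labels read from $\nu$ to $\mu$. The polynomial generators of $R$ act by zero. A crossing exchanges two neighbouring labels if they commute, and acts by zero otherwise. Concatenation of chains gives nonzero associative homomorphisms
\begin{equation}\label{eq:concat}
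N(\nu,\eta)\circ N(\mu,\nu)\longrightarrow N(\mu,\eta).
\end{equation}

\begin{definition}
For a duality datum $\DD$, put $H_\DD(\mu,\nu)=\cF_\DD(N(\mu,\nu))$ if $\mu\le\nu$, and $H_\DD(\mu,\nu)=0$ otherwise. The \emph{Gram matrix} $\sG(\DD)$ has the entry $[H_\DD(\mu,\nu)]\in K$ in row $\nu$ and column $\mu$.
\end{definition}

For $\mu\le\nu$ the module $H_\DD(\mu,\nu)$ is simple. It is $\mathbf 1$ if $\mu=\nu$, and it is $L_k$ for a $k$-pair. By Theorem \ref{thm:F}(2), Theorem \ref{thm:R}(1) and the definition of a duality datum,
\begin{equation}\label{eq:dH}
\de(\D L_k,H_\DD(\mu,\nu))\le1,\qquad\de(\D^2L_k,H_\DD(\mu,\nu))=0 .
\end{equation}

\begin{proposition}\label{prop:gram}
In the minuscule representation,
\[
\sG(\Refl_k\DD)=y_k([\D L_k])\;\bar s_k^{-1}\;\sG(\DD)\;y_k(-[L_k])\;\bar s_k .
\]
\end{proposition}

\begin{proof}
The functor $\cF_\DD$ gives a ring homomorphism $\Q[N^-]\to\Q\otimes K$, that is, a point $g(\DD)\in N^-(\Q\otimes K)$. The class of $N(\mu,\nu)$ is the matrix coefficient $\langle v_\nu^*,g\,v_\mu\rangle$. So $\sG(\DD)$ is the matrix of $g(\DD)$.

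Choose a reduced word of $w_0$ with $k_1=k$, and put $F_a=\Ad(\bar w_{a-1})f_{k_a}$. Write
\[
g(\DD)=\exp(t_\ell F_\ell)\cdots\exp(t_1F_1).
\]
In \eqref{eq:minor}, $F_b$ kills $\bar w_{a-1}v$ for $b<a$, and it kills $(\bar w_av)^*$ for $b>a$. Hence the minor takes the value $t_a$, and $t_a=[C_a]$.

The root vectors of the word $(k_2,\dots,k_\ell,k^*)$ are $\Ad(\bar s_k^{-1})F_2,\dots,\Ad(\bar s_k^{-1})F_\ell$ and $f_k$. By Theorem \ref{thm:F}(4), the coordinates of $g(\Refl_k\DD)$ for this word are $[C_2],\dots,[C_\ell],[\D L_k]$. The formula follows.
\end{proof}

\section{Exceptional systems and their mutations}\label{sec:mutation}

\subsection{Equivariant objects}
By \eqref{eq:concat},
\[
A=\bigoplus_{\mu\le\nu}H_{\DD_0}(\mu,\nu)
\]
is a finite-dimensional algebra in $\cC$, with idempotents $1_\mu$ and $1_\nu A1_\mu=H_{\DD_0}(\mu,\nu)$. Its products $H_{\DD_0}(\nu,\eta)\otimes H_{\DD_0}(\mu,\nu)\to H_{\DD_0}(\mu,\eta)$ are surjective, since $\cF_{\DD_0}$ is exact.

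Let $\cT$ be the homotopy category of bounded complexes of finitely generated projective right $A$-modules. An \emph{equivariant object} is such a complex with a compatible structure of a complex in $\cC$. For equivariant $E$ and $F$, the Hom complex $\Hom^\bullet(E,F)\subset F\otimes\D^{-1}E$ is a complex in $\cC$, and composition is a morphism in $\cC$. For a bounded complex $V$ in $\cC$,
\[
\Hom^\bullet(E,V\otimes F)=V\otimes\Hom^\bullet(E,F),\qquad
\Hom^\bullet(V\otimes E,F)=\Hom^\bullet(E,F)\otimes\D^{-1}V .
\]

Suppose that two equivariant objects $E,E'$ are exceptional and isomorphic in $\cT$. Then $\Hom(E,E')$ is a one-dimensional module, hence trivial. So any isomorphism $E\simeq E'$ respects the module structures on all Ext groups. We may therefore regard exceptional equivariant objects up to isomorphism in $\cT$.

\begin{definition}
An \emph{exceptional system} with datum $\DD$ is a family $\EE=(E_\mu)_{\mu\in\sP}$ of equivariant objects generating $\cT$, such that
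\begin{enumerate}
\item[(E1)] $\Ext^\bullet(E_\mu,E_\nu)$ is $H_\DD(\mu,\nu)$, concentrated in degree $0$;
\item[(E2)] for $\mu\le\nu\le\eta$, the composition $H_\DD(\nu,\eta)\otimes H_\DD(\mu,\nu)\to H_\DD(\mu,\eta)$ is nonzero, and hence surjective.
\end{enumerate}
\end{definition}

The family $\EE_0=(1_\mu A)$ is an exceptional system with datum $\DD_0$. Any system is a full strong exceptional collection, for any total order refining that of $\sP$.

\subsection{Mutations}
Let $\EE$ be a system with datum $\DD$. Fix $k\in J$ and put $L=L_k$ and $H=H_\DD$. For a $k$-pair $(\mu^+,\mu^-)$, let $C=\Hom^\bullet(E_{\mu^+},E_{\mu^-})$, whose cohomology is $L$. Define an equivariant object $R_\mu$ by the triangle
\begin{equation}\label{eq:triangle}
E_{\mu^+}\longrightarrow\D C\otimes E_{\mu^-}\longrightarrow R_\mu\longrightarrow E_{\mu^+}[1],
\end{equation}
where the first map is adjoint to evaluation. This is the usual right mutation of an exceptional pair.

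Let $\EE\bb_k$ be the family obtained by replacing $(E_{\mu^+},E_{\mu^-})$ with $(E_{\mu^-},R_\mu)$ for every $k$-pair. We call the objects $E_\nu$ with $\langle h_k,\nu\rangle\le0$ \emph{kept}. They are the objects common to both families.

\begin{theorem}\label{thm:mutation}
$\EE\bb_k$ is an exceptional system with datum $\Refl_k\DD$.
\end{theorem}

\begin{proof}
It generates $\cT$ by \eqref{eq:triangle}.

\emph{Step 1: all Ext groups lie in degree $0$.}

(a) For any $\nu$, $\Ext^\bullet(E_\nu,R_\mu)$ is computed by the cone of
\[
H(\nu,\mu^+)\longrightarrow\D L\otimes H(\nu,\mu^-).
\]
If the source is nonzero, it is simple, and the map is adjoint to a nonzero composition. So the map is injective. Thus $\Ext^\bullet(E_\nu,R_\mu)$ lies in degree $0$ and is a quotient of $\D L\otimes H(\nu,\mu^-)$.

(b) For any equivariant $Z$ there is a long exact sequence
\begin{equation}\label{eq:les}
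\cdots\to\Ext^i(R_\mu,Z)\to\Ext^i(E_{\mu^-},Z)\otimes L\to\Ext^i(E_{\mu^+},Z)\to\cdots,
\end{equation}
in which the second map is composition. If $Z$ is kept, this map is surjective by Lemma \ref{lem:lift} and (E2). So $\Ext^\bullet(R_\mu,Z)$ lies in degree $0$.

(c) By \eqref{eq:les} and (a), $\Ext^\bullet(R_\mu,R_\nu)$ lies in degrees $0$ and $1$. By \eqref{eq:les}, so does $\Ext^\bullet(R_\mu,E_{\nu^+})$. The triangle defining $R_\nu$ and (b) then show that $\Ext^\bullet(R_\mu,R_\nu)$ lies in degrees $-1$ and $0$. Hence it lies in degree $0$.

\emph{Step 2: \textup{(E1)}.} Consider the matrix of Euler characteristics with values in $K$. By \eqref{eq:triangle}, mutation changes its columns and its rows for each $k$-pair by
\begin{align*}
(\mathrm{col}_+,\mathrm{col}_-)&\longmapsto(\mathrm{col}_-,\ [L]\,\mathrm{col}_--\mathrm{col}_+),\\
(\mathrm{row}_+,\mathrm{row}_-)&\longmapsto(\mathrm{row}_-,\ [\D L]\,\mathrm{row}_--\mathrm{row}_+).
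\end{align*}
Since $\bar s_kv_{\mu^+}=v_{\mu^-}$ and $\bar s_kv_{\mu^-}=-v_{\mu^+}$, these are the operations in Proposition \ref{prop:gram}. So the new matrix is $\sG(\Refl_k\DD)$. Its entries are zero or classes of simple modules, and Step 1 gives (E1).

\emph{Step 3: \textup{(E2)}.} We first record a consequence of \eqref{eq:les}. Let $Z$ be in the new family, with $\Hom(R_\mu,Z)\ne0$. Since $\Ext^{-1}(E_{\mu^+},Z)=0$, the composition
\begin{equation}\label{eq:star}
\Hom(R_\mu,Z)\otimes\Hom(E_{\mu^-},R_\mu)\longrightarrow\Hom(E_{\mu^-},Z)
\end{equation}
is nonzero. It is therefore surjective.

Now take $Z_1,Z_2,Z_3$ in the new family, with $\Hom(Z_1,Z_2)$ and $\Hom(Z_2,Z_3)$ nonzero. By (E1), $\Hom(Z_1,Z_3)\ne0$.

Suppose that $Z_1$ and $Z_2$ are kept. If $Z_3$ is kept, there is nothing to prove. If $Z_3=R_\eta$, then $\Hom(Z_2,E_{\eta^-})\ne0$ by (a). The composite
\[
\D L\otimes\Hom(Z_2,E_{\eta^-})\otimes\Hom(Z_1,Z_2)\to\D L\otimes\Hom(Z_1,E_{\eta^-})\to\Hom(Z_1,R_\eta)
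\]
is surjective, and it factors through the composition for $(Z_1,Z_2,Z_3)$.

Suppose that $Z_1$ is kept and $Z_2=R_\nu$. Then $\Hom(Z_1,E_{\nu^-})\ne0$ by (a). By \eqref{eq:star} and the previous case, some composite $Z_1\to E_{\nu^-}\to R_\nu\to Z_3$ is nonzero.

Finally suppose that $Z_1=R_\mu$. By \eqref{eq:star} and the previous cases, some composite $E_{\mu^-}\to R_\mu\to Z_2\to Z_3$ is nonzero.
\end{proof}

\begin{proposition}\label{prop:braid}
The operations $\EE\mapsto\EE\bb_k$ define a right action of $\Br$ on the isomorphism classes of exceptional systems.
\end{proposition}

\begin{proof}
The inverse operation is left mutation. It replaces $(E_{\mu^+},E_{\mu^-})$ by $(F,E_{\mu^+})$, where $F[1]$ is the cone of the evaluation $C\otimes E_{\mu^+}\to E_{\mu^-}$. Left and right mutation of exceptional pairs are mutually inverse, so we only need to see that the new family is a system. Steps 1 and 3 above apply after reversing the arrows, the tensor factors and the order of $\sP$. We have $\Ext^\bullet(F,E_{\mu^+})=\D^{-1}L$. So the operations of Step 2, with $\D^{-1}L$ in place of $L$, take the new Euler matrix to $\sG(\DD)$. By Proposition \ref{prop:gram}, that matrix is $\sG(\Refl_k^{-1}\DD)$.

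The braid relation between $j$ and $k$ can be checked on each orbit of $\langle s_j,s_k\rangle$ in $\sP$. If $j$ and $k$ are adjacent, a nontrivial orbit is a chain of three elements. The relation is then the usual one for mutations of an exceptional triple \cite{BP}.

If $j$ and $k$ are not adjacent, the only nontrivial case is a square with objects $Z_0<Z_1,Z_2<Z_3$. In either order, the two operations produce $Z_3$, the right mutations of $Z_1$ and $Z_2$ through $Z_3$, and a fourth object. After the first operation, the two middle objects of the square are mutually orthogonal by (E1). Hence the fourth object is the projection of $Z_0$ to ${}^\perp\langle Z_1,Z_2,Z_3\rangle$, shifted by $2$. This description is symmetric in $j$ and $k$.
\end{proof}

\section{Kirillov--Reshetikhin algebras}\label{sec:KR}

\subsection{Morphisms between different systems}

\begin{definition}
An equivariant object $Z$ \emph{precedes} a system $\EE$ with datum $\DD=(L_j)$ if the modules $M_\mu=\Ext^\bullet(Z,E_\mu)$ satisfy the following:
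\begin{enumerate}
\item[(P1)] every $M_\mu$ is simple and lies in degree $0$;
\item[(P2)] the composition $H_\DD(\varpi,\mu)\otimes M_\varpi\to M_\mu$ is surjective for all $\mu$;
\item[(P3)] $\de(\D^mL_j,M_\varpi)=0$ for all $j\in J$ and $m\ge1$.
\end{enumerate}
\end{definition}

The object $E_\varpi$ precedes $\EE$. By (P2) and (E2), the composition $H_\DD(\mu,\nu)\otimes M_\mu\to M_\nu$ is surjective whenever $\mu\le\nu$.

\begin{lemma}\label{lem:precede}
If $Z$ precedes $\EE$, then $Z$ precedes $\EE\bb_k$.
\end{lemma}

\begin{proof}
Put $L=L_k$ and $H=H_\DD$. As in Step 1(a) of Theorem \ref{thm:mutation}, $\Ext^\bullet(Z,R_\mu)$ lies in degree $0$, and there is an exact sequence
\begin{equation}\label{eq:rec}
0\to M_{\mu^+}\to\D L\otimes M_{\mu^-}\to\Hom(Z,R_\mu)\to0 .
\end{equation}
By (P2), (P3), \eqref{eq:dH} and Theorem \ref{thm:R}(1), every $\nu$ satisfies
\[
\de(\D L,M_\nu)\le1,\qquad\de(\D^2L,M_\nu)=0 .
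\]
So the middle term of \eqref{eq:rec} has length at most $2$. If it were simple, we would get $\de(\D^2L,M_{\mu^+})\ge\de(\D^2L,\D L)=1$, a contradiction. Hence $\Hom(Z,R_\mu)$ is simple. This proves (P1).

The least object of the new system is the kept object $E_\beta$, where $\beta=s_k\varpi$. So (P2) is clear for kept targets. For the target $R_\mu$, we have $\Hom(E_\beta,R_\mu)\ne0$, and hence $\beta\le\mu^-$. The surjection
\[
\D L\otimes H(\beta,\mu^-)\otimes M_\beta\to\D L\otimes M_{\mu^-}\to\Hom(Z,R_\mu)
\]
factors through $\Hom(E_\beta,R_\mu)\otimes M_\beta$. This proves (P2).

Write $\Refl_k\DD=(L'_j)$. For $m\ge1$, the module $\D^mL'_j$ is a subquotient of a product of modules $\D^{m'}L_{j'}$ with $m'\ge1$. So $\de(\D^mL'_j,M_\varpi)=0$. This is (P3) when $\beta=\varpi$. Otherwise $M_\beta$ is a quotient of $\D^{-1}L'_k\otimes M_\varpi$. Then (P3) follows from $\de(\D^{m+1}L'_j,L'_k)=0$, which holds because $\Refl_k\DD$ is a duality datum.
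\end{proof}

\begin{proposition}\label{prop:all}
Let $b$ be a positive braid. Then $E_\varpi$ precedes $\EE b$. Moreover, every $E_\mu$ precedes $\EE\Gar b$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{lem:precede}. For the second, let $(k_1,\dots,k_t)$ be the labels of a saturated chain from $\mu$ down to $\varpi$. This is a reduced word, and $E_\mu$ is the least object of $\EE\bb_{k_1}\cdots\bb_{k_t}$. The braid $\bb_{k_1}\cdots\bb_{k_t}$ is a left divisor of $\Gar$. Now apply Proposition \ref{prop:braid} and the first assertion.
\end{proof}

\subsection{The algebra}
Starting from $\EE_0$, define systems $\EE_n=(E^{(n)}_\mu)$ for all $n\in\Z$ by $\EE_n=\EE_{n-1}\bb_{j_n}$. The datum of $\EE_n$ is $\DD_n$. Every pair mutated at the $n$-th step has the fundamental module $S_n$ as its Hom space.

Let $\cdots<n_0<n_1<\cdots$ be the positions of the letter $\imath$ in $(j_n)$. The least object $E^{(n)}_\varpi$ changes only at these positions. Put
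\[
O(a)=E^{(n)}_\varpi\quad(n_a\le n<n_{a+1}),\qquad V_a=S_{n_a}=\Hom(O(a-1),O(a)).
\]

\begin{proposition}\label{prop:KR}
For $a\le b$, the space $\KR(a,b)=\Ext^\bullet(O(a),O(b))$ lies in degree $0$. Composition identifies it with the KR module which is the head of $V_b\otimes\cdots\otimes V_{a+1}$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:all}, $O(a)$ precedes $\EE_{n_b-1}$ for $b>a$. This system contains $O(b-1)$ and $O(b)$, at the weights $\varpi$ and $\varpi-\alpha_\imath$. So $\KR(a,b)$ is a simple quotient of $V_b\otimes\KR(a,b-1)$. Now use induction and Theorem \ref{thm:Q}(2).
\end{proof}

\begin{definition}
The \emph{KR algebra} at the node $\bar\imath$ is the $\Z$-algebra $\KR=\bigoplus_{a\le b}\KR(a,b)$.
\end{definition}

By Proposition \ref{prop:KR}, $\KR$ does not depend on our constructions. It is obtained from the tensor algebra of the sequence $(V_a)$ by replacing each component with its head.

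A right $\KR$-module is a family $(M_a)$ with maps $M_b\otimes\KR(a,b)\to M_a$. It is \emph{torsion} if every element of every $M_b$ is killed by $\KR(a,b)$ for $a\ll0$. The $V_a$ are finite-dimensional and generate $\KR$, so the torsion modules form a localizing subcategory of the category $\Gr\KR$ of all modules. The quotient $\QGr\KR$ is the category of quasi-coherent sheaves on the noncommutative projective scheme defined by $\KR$.

\subsection{The derived category}
Put $T_n=\bigoplus_\mu E^{(n)}_\mu$ and $A_n=\End(T_n)$. Then $T_n$ is a tilting object, so $\cT\simeq D^b(\operatorname{mod}A_n)$. Since $A_n$ is directed, its global dimension is less than $|\sP|$. By Theorem \ref{thm:Q}(3) and Proposition \ref{prop:all}, the following hold for $n\le m-N$:
\begin{equation}\label{eq:factor}
\parbox{0.82\textwidth}{$\Ext^i(T_n,T_m)=0$ for $i\ne0$, and every morphism $T_n\to T_m$ factors through a direct sum of copies of $E^{(m)}_\varpi$.}
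\end{equation}
We call $B\in\cT$ \emph{positive} if $\Ext^i(T_n,B)=0$ for all $i\neq0$ and all $n\ll0$. For example, $T_0$ is positive.

\begin{lemma}\label{lem:gen}
Let $B$ be positive, let $m\ll0$, and put $O=E^{(m)}_\varpi$. For $n\le m-N$, every morphism $T_n\to B$ factors through a direct sum of copies of $O$. Hence the object $B_1$ in the triangle
\[
B_1\to\Hom(O,B)\otimes O\to B\to B_1[1]
\]
is positive.
\end{lemma}

\begin{proof}
The object $B$ corresponds to an $A_m$-module. So it has a finite left resolution by direct summands of sums of copies of $T_m$. Since $\Ext^{>0}(T_n,T_m)=0$, a morphism $T_n\to B$ lifts to the term of degree $0$. The first assertion now follows from \eqref{eq:factor}. The second follows from the first, since $O$ and $B$ are positive.
\end{proof}

\begin{proposition}\label{prop:conservative}
Let $Z$ be an object of the unbounded derived category $D(A)$. If the $\KR$-module $\bigoplus_a\Ext^i(O(a),Z)$ is torsion for every $i$, then $Z=0$.
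\end{proposition}

\begin{proof}
Let $B$ be positive, and let $f\colon B\to Z[i]$. Choose $m_0$ as in Lemma \ref{lem:gen}, and put $O_0=E^{(m_0)}_\varpi$. For $m\ll m_0$, put $O=E^{(m)}_\varpi$. The finite-dimensional space $f\circ\Hom(O_0,B)$ consists of torsion elements, so it is killed by $\Hom(O,O_0)$. Every morphism $O\to B$ factors through copies of $O_0$. Hence $f$ kills $\Hom(O,B)$, and $f$ factors through $B\to B_1[1]$.

Repeating the argument $s=|\sP|$ times, we see that $f$ factors through a morphism $B\to B_s[s]$ with $B_s$ positive. For $n\ll0$, both $B$ and $B_s$ correspond to $A_n$-modules. The morphism is then zero, by the bound on the global dimension. So $f=0$. Taking $B=T_0=A$ gives $Z=0$.
\end{proof}

\begin{theorem}\label{thm:quantum}
Let $\imath$ be a minuscule vertex of $\Delta$, and let $\KR$ be the KR algebra of $U_q(L\g)$ at the node $\bar\imath$. There is an equivalence
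\[
D(A)\simeq D(\QGr\KR)
\]
which sends $O(a)$ to the image of the representable module $\KR(-,a)$.

For every $b\in\Br$, the objects of $\EE_0b$ are sent into $\QGr\KR$. They form a full strong exceptional collection of compact generators. Its Hom spaces are the modules $H_\DD(\mu,\nu)$, where $\DD$ is obtained from $\DD_0$ by the reflections prescribed by $b$.
\end{theorem}

\begin{proof}
Consider the dg category with objects $a\in\Z$, whose complex of morphisms from $a$ to $b$ is $\Hom^\bullet(O(a),O(b))$ for $a<b$, is $\ko$ for $a=b$, and is $0$ for $a>b$. By Proposition \ref{prop:KR}, it is quasi-equivalent to $\KR$. So we have a functor
\[
\Gamma\colon D(A)\to D(\Gr\KR),\qquad\Gamma(Z)_a=\Hom^\bullet(O(a),Z),
\]
with a left adjoint $\Psi$ sending $\KR(-,b)$ to $O(b)$. Both functors preserve direct sums. Call a complex torsion if its cohomology is torsion.

For $M=\KR(-,b)$, the cone of the unit $M\to\Gamma\Psi M$ has cohomology only in the components $a>b$, so it is torsion. The representable modules generate $D(\Gr\KR)$. Hence the cone of the unit is torsion for every $M$.

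By Proposition \ref{prop:conservative}, it follows that $\Psi$ kills torsion complexes. The functor $\Gamma$ applied to the counit $\Psi\Gamma Z\to Z$ is a retraction of the unit at $\Gamma Z$, so it has torsion cone. By Proposition \ref{prop:conservative} again, the counit is an isomorphism. Thus $D(A)$ is equivalent to the quotient of $D(\Gr\KR)$ by the torsion complexes. This quotient is $D(\QGr\KR)$; see \cite[\S5]{Kr}.

Let $b\in\Br$. For $n\ll0$, the braid $\bb_{j_{n+1}}\cdots\bb_{j_0}$ is left divisible by a large power of $\Gar$. Hence $\EE_0b=\EE_n\Gar b'$ with $b'$ positive. By Proposition \ref{prop:all}, the objects of $\EE_0b$ are positive, so their images lie in $\QGr\KR$. The last assertions follow from Theorem \ref{thm:mutation} and Proposition \ref{prop:braid}.
\end{proof}

\begin{remark}
At a cominuscule node, the KR modules are irreducible over $U_q(\g)$ \cite{Ch}, and $\KR$ is the $\Z$-algebra of the quantum homogeneous coordinate ring of $G/P$. At the adjoint node of $F_4$ or $G_2$, the $m$-th KR module is the sum of the irreducible modules of highest weights $0,\theta,\dots,m\theta$, where $\theta$ is the highest root. So $\KR$ has the Hilbert series of a singular variety, the projective cone over the adjoint variety. Its derived category nevertheless has a full strong exceptional collection, of length $27$ or $8$.
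\end{remark}

\section{Yangians and cominuscule varieties}

\subsection{Reduction to the Yangian}
Put $q=e^{\hbar/2}$. We extend $\ko$ to the field of Puiseux series in $\hbar$, with valuation ring $\mathfrak o$. Let $U_\hbar$ be the quantum loop algebra over $\C[[\hbar]]$. Let $\mathcal J$ be the kernel of the map $U_\hbar\to U(\g)$ which sends $\hbar$ to $0$ and the loop variable to $1$. It is a Hopf ideal, and $\bigoplus_m\mathcal J^m/\mathcal J^{m+1}$ is the Yangian $Y_\hbar(\g)$ \cite{Dr,GM}. We give $Y(\g)=Y_\hbar(\g)/(\hbar-1)$ the induced Hopf structure, in which $\g$ is primitive.

Call a $U_\hbar$-stable $\mathfrak o$-lattice $\Lambda$ in a module \emph{admissible} if $\mathcal J\Lambda\subset\hbar\Lambda$. Then $\overline\Lambda=\Lambda\otimes_{\mathfrak o}\C$ is a $Y(\g)$-module, on which the class of $x\in\mathcal J^m$ acts as $\hbar^{-m}x$. Admissibility passes to tensor products, duals and subquotients. Reduction commutes with tensor products and duals.

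\begin{lemma}\label{lem:red}
Every simple $M\in\cC$ has an admissible lattice whose reduction $\overline M$ is simple. The assignment $[M]\mapsto[\overline M]$ is an injective ring homomorphism from $K$ to the Grothendieck ring of finite-dimensional $Y(\g)$-modules, and it commutes with $\D$.
\end{lemma}

\begin{proof}
Gautam--Toledano Laredo \cite[Theorem 1.4]{GTL} constructed a homomorphism $\Phi$ from $U_\hbar$ to the graded completion of $Y_\hbar(\g)$. It induces the above degeneration, and it exponentiates the roots of Drinfeld polynomials.

Write the roots of the Drinfeld polynomials of $M$ as $e^{\hbar a}$ with $a\in\frac12\Z$. Let $\overline M$ be the simple $Y(\g)$-module with roots $a$. Let a homogeneous element $y\in Y_\hbar(\g)$ act on $\overline M[[\hbar]]$ by $\hbar^{\deg y}y$, and pull this action back by $\Phi$. We obtain an admissible lattice with reduction $\overline M$. The module it spans is simple because $\overline M$ is, and it has the Drinfeld polynomials of $M$. So it is $M$.

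Different modules $M$ give different modules $\overline M$. By the Brauer--Nesbitt theorem, the class of a reduction does not depend on the admissible lattice. This gives the compatibility with products and duals.
\end{proof}

\begin{proposition}\label{prop:transfer}
There is an algebra $\overline A=\bigoplus\overline{H_{\DD_0}(\mu,\nu)}$ in the category of $Y(\g)$-modules, with surjective products. The results of Sections \ref{sec:mutation} and \ref{sec:KR} hold for $\overline A$, with every simple module replaced by its reduction and with condition \textup{(P3)} omitted from the conclusions.
\end{proposition}

\begin{proof}
Choose lattices $\Lambda_{\mu\nu}\subset H_{\DD_0}(\mu,\nu)$ as in Lemma \ref{lem:red}, with $\Lambda_{\mu\mu}=\mathfrak o$. Multiply a product map of $A$ by the power of $\hbar$ for which it preserves the lattices and has nonzero reduction. The reduction is surjective, since its target is simple. By Nakayama's lemma,
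\[
\Lambda_{\nu\eta}\cdot\Lambda_{\mu\nu}=\hbar^{c(\mu,\nu,\eta)}\Lambda_{\mu\eta}\qquad\text{for some }c(\mu,\nu,\eta)\in\Q .
\]
Replace each $\Lambda_{\mu\nu}$ by $\hbar^{-c(\varpi,\mu,\nu)}\Lambda_{\mu\nu}$. This leaves the $\Lambda_{\varpi\nu}$ unchanged, and makes every $c(\varpi,\mu,\nu)$ zero. Associativity for $\varpi\le\mu\le\nu\le\eta$ then gives $c(\mu,\nu,\eta)=0$. So $\bigoplus\Lambda_{\mu\nu}$ is an algebra with surjective products, and we let $\overline A$ be its reduction.

Now perform the same mutations over $\overline A$ and over $A$. In Sections \ref{sec:mutation} and \ref{sec:KR}, the theory of $R$-matrices was used only to determine classes of modules. This happened in Step 2 of Theorem \ref{thm:mutation} and its analogue for left mutations, in the proof of (P1) in Lemma \ref{lem:precede}, and in naming the simple module of Proposition \ref{prop:KR}. All the other arguments are valid over any Hopf algebra with bijective antipode whose one-dimensional modules are trivial.

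The classes in question are computed by the row and column operations of Step 2 and by \eqref{eq:rec}. By Lemma \ref{lem:red} and induction on the number of mutations, the classes over $\overline A$ are the reductions of those over $A$. So they are again zero or classes of simple modules, and the inductions go through.
\end{proof}

\subsection{The main theorem}
Let $X=G/P$ be the cominuscule variety attached to a node $\bar\imath$ of $\g$, where $G$ is simply connected. Let $\cO(1)$ be the ample generator of its Picard group. By the table in the Introduction, $\imath$ is a minuscule vertex of $\Delta$. The node is long, so $\imath$ occurs once in each period of $(j_n)$.

\begin{theorem}\label{thm:classical}
To every $b\in\Br$ there is attached a full strong exceptional collection $\EE_0b=(E_\mu)_{\mu\in\sP}$ of $G$-equivariant vector bundles on $X$. Let $\DD$ be the corresponding reflection of $\DD_0$. Then the following hold.
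\begin{enumerate}
\item The action of $\g$ on the Hom spaces between bundles of these collections extends to $Y(\g)$, compatibly with composition. We have
\[
\Hom(E_\mu,E_\nu)\simeq\overline{H_\DD(\mu,\nu)} .
\]
This module is simple if $\mu\le\nu$, and zero otherwise. Compositions along $\mu\le\nu\le\eta$ are surjective.
\item The generator $\bb_k$ acts by the exact sequences of vector bundles
\[
0\to E_{\mu^+}\to\Hom(E_{\mu^+},E_{\mu^-})^*\otimes E_{\mu^-}\to R_\mu\to0,
\]
one for each $k$-pair. It replaces $\DD$ by $\Refl_k\DD$.
\item Let $b'$ be a positive braid, and let $F$ belong to $\EE_0bb'$. Then $\Hom(E_\varpi,F)$ is a simple $Y(\g)$-module, and the higher Ext groups vanish. If $\Gar$ is a left divisor of $b'$, the same holds with any $E_\mu$ in place of $E_\varpi$.
\item The period of the twisted Coxeter word acts as the twist by $\cO(1)$:
\[
E^{(n+p)}_\mu\simeq E^{(n)}_\mu\otimes\cO(1)\qquad(n\in\Z,\ \mu\in\sP).
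\]
\end{enumerate}
\end{theorem}

\begin{proof}
We work over $\overline A$, using Proposition \ref{prop:transfer}. Let $V(m)$ be the irreducible $\g$-module whose highest weight is $m$ times the fundamental weight at $\bar\imath$. At a cominuscule node, the $m$-th KR module has the character of $V(m)$ \cite{Ch}. So $\KR(a,b)\simeq V(b-a)$ as $\g$-modules.

The products of $\KR$ are surjective and $\g$-linear. Fix a highest weight vector in each $V_a$, and use products of these vectors to normalize the isomorphisms above. The products of $\KR$ then become the Cartan products. Thus $\KR$ is the $\Z$-algebra of the homogeneous coordinate ring $\bigoplus_mV(m)$ of $X$. By Serre's theorem, $\QGr\KR$ is the category of quasi-coherent sheaves on $X$.

Passing to compact objects in Theorem \ref{thm:quantum}, we obtain an equivalence $\cT\simeq D^b(\operatorname{coh}X)$ which sends $O(a)$ to $\cO(a)$. An object $E$ of $\EE_0b$ becomes the coherent sheaf associated with $\bigoplus_{a\ll0}\Hom(O(a),E)$. This sheaf is $G$-equivariant, and the equivalence is $\g$-linear on Hom spaces.

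For $n\gg0$ we have $\EE_n=\EE_0b\,\Gar b'$ with $b'$ positive. So Proposition \ref{prop:all} gives $\Ext^i(E,\cO(a))=0$ for $i>0$ and $a\gg0$. Hence $\mathcal{E}xt^i(E,\cO)=0$ for $i>0$. Since $X$ is smooth, $E$ is locally free. Now (1) and (2) follow from Theorem \ref{thm:mutation}, and (3) follows from Proposition \ref{prop:all}.

It remains to prove (4). The shift $\tau$ preserves $\mathcal J$, so it induces a Hopf automorphism of $Y(\g)$ which is the identity on $\g$. For $a\ll0$, put
\[
M_a=\Hom(O(a),E^{(n)}_\mu),\qquad M'_a=\Hom(O(a+1),E^{(n+p)}_\mu).
\]
These modules are simple. Their classes are computed from the data $\DD_m$ by \eqref{eq:rec}. Since $\DD_{m+p}=\tau\DD_m$ and $n_{a+1}=n_a+p$, we have $M'_a\simeq\tau M_a$ and $V_{a+1}\simeq\tau V_a$.

For $a\ll0$, the action map $M_a\otimes V_a\to M_{a-1}$ is surjective. Indeed, by Lemma \ref{lem:gen}, applied with $O=O(a)$, the module $M_{a'}$ is generated by $M_a$ for $a'\ll a$, and this action factors through $M_{a-1}$. So the map is nonzero, and its target is simple. The same holds over $A$. There $V_a$ is real, so Theorem \ref{thm:R}(2) shows that the target occurs once as a composition factor of the source. By Lemma \ref{lem:red}, this remains true after reduction. Hence the action map is unique up to a scalar.

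Rescaling successively as $a$ decreases, we can therefore choose the isomorphisms $\tau M_a\simeq M'_a$ so that they commute with the actions. As a $\g$-linear map, the isomorphism $\tau V_a\simeq V_{a+1}$ is a scalar on $V(1)$, and we may normalize it to be the identity. So $\bigoplus M_a$ and $\bigoplus M'_a$ are isomorphic graded modules over $\bigoplus_mV(m)$. Their sheaves are $E^{(n)}_\mu$ and $E^{(n+p)}_\mu\otimes\cO(-1)$.
\end{proof}

\begin{example}
Let $\g$ be of type $B_2$. Then $\Delta=A_3$, $X=Q^3$, and $\sP$ is a chain of four elements. The twisted Coxeter element $s_1s_2\sigma$ gives the period $(1,2,3,2)$.

One period turns $(E_1,E_2,E_3,E_4)$ into a collection beginning with $(E_2,E_4)$. Since $E_1=\cO$, part (4) gives $E_2=\cO(1)$ and $E_4=\cO(2)$. The remaining bundle is determined by the other three. Thus $\EE_0$ is Kapranov's collection
\[
\bigl(\cO,\ \cO(1),\ \mathcal S^\vee(1),\ \cO(2)\bigr),
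\]
where $\mathcal S$ is the spinor bundle.

The duality datum consists of the vector module and two spin modules, of dimensions $5,4,4$. The other simple modules $\Hom(E_1,E_3)$, $\Hom(E_2,E_4)$ and $\Hom(E_1,E_4)$ have dimensions $16$, $5$ and $14$. The composition
\[
\Hom(E_3,E_4)\otimes\Hom(E_2,E_3)\longrightarrow\Hom(E_2,E_4)
\]
is the morphism of Dorey's rule from two spin modules onto a vector module. The last mutation of the period is the spinor sequence
\[
0\to\mathcal S^\vee(1)\to\cO(2)^{\oplus4}\to\mathcal S^\vee(2)\to0 .
\]
\end{example}

\begin{thebibliography}{KKOP3}
\bibitem[BP]{BP} A.~Bondal and A.~Polishchuk, \emph{Homological properties of associative algebras: the method of helices}, Russian Acad. Sci. Izv. Math. \textbf{42} (1994).
\bibitem[Ch]{Ch} V.~Chari, \emph{On the fermionic formula and the Kirillov--Reshetikhin conjecture}, Int. Math. Res. Not. (2001).
\bibitem[CP]{CP96} V.~Chari and A.~Pressley, \emph{Yangians, integrable quantum systems and Dorey's rule}, Comm. Math. Phys. \textbf{181} (1996).
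\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Quantum groups}, Proc. ICM (Berkeley, 1986).
\bibitem[FM]{FM} D.~Faenzi and L.~Manivel, \emph{On the derived category of the Cayley plane II}, Proc. Amer. Math. Soc. \textbf{143} (2015).
\bibitem[Fo]{Fo} A.~Fonarev, \emph{Full exceptional collections on Lagrangian Grassmannians}, Int. Math. Res. Not. (2022).
\bibitem[FO]{FO} R.~Fujita and S.-j.~Oh, \emph{Q-data and representation theory of untwisted quantum affine algebras}, Comm. Math. Phys. \textbf{384} (2021).
\bibitem[GTL]{GTL} S.~Gautam and V.~Toledano Laredo, \emph{Yangians and quantum loop algebras}, Selecta Math. \textbf{19} (2013).
\bibitem[GM]{GM} N.~Guay and X.~Ma, \emph{From quantum loop algebras to Yangians}, J. Lond. Math. Soc. \textbf{86} (2012).
\bibitem[GH]{GH} M.~Guest and N.-K.~Ho, \emph{Kostant, Steinberg, and the Stokes matrices of the tt*-Toda equations}, arXiv:1802.01126.
\bibitem[KKK]{KKK} S.-J.~Kang, M.~Kashiwara and M.~Kim, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}, Invent. Math. \textbf{211} (2018).
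\bibitem[KKKO]{KKKO} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.-j.~Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015).
\bibitem[Ka]{Ka} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. \textbf{92} (1988).
\bibitem[KKOP1]{KKOP1} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{Monoidal categorification and quantum affine algebras}, Compos. Math. \textbf{156} (2020).
\bibitem[KKOP2]{KKOP2} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{PBW theory for quantum affine algebras}, J. Eur. Math. Soc. \textbf{26} (2024); arXiv:2011.14253.
\bibitem[KKOP3]{KKOP3} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{Monoidal categorification and quantum affine algebras II}, Invent. Math. \textbf{236} (2024).
\bibitem[KO]{KO} M.~Kashiwara and S.-j.~Oh, \emph{Categorical relations between Langlands dual quantum affine algebras: doubly laced types}, J. Algebraic Combin. \textbf{49} (2019).
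\bibitem[KR]{KlR} A.~Kleshchev and A.~Ram, \emph{Homogeneous representations of Khovanov--Lauda algebras}, J. Eur. Math. Soc. \textbf{12} (2010).
\bibitem[Kr]{Kr} H.~Krause, \emph{Deriving Auslander's formula}, Doc. Math. \textbf{20} (2015).
\bibitem[KP]{KP} A.~Kuznetsov and A.~Polishchuk, \emph{Exceptional collections on isotropic Grassmannians}, J. Eur. Math. Soc. \textbf{18} (2016).
\bibitem[LT]{LT} T.~Lam and N.~Templier, \emph{The mirror conjecture for minuscule flag varieties}, arXiv:1705.00758.
\bibitem[Mi]{Mi} H.~Minamoto, \emph{Ampleness of two-sided tilting complexes}, Int. Math. Res. Not. (2012).
\bibitem[NT]{NT} M.~Nazarov and V.~Tarasov, \emph{Representations of Yangians with Gelfand--Zetlin bases}, J. Reine Angew. Math. \textbf{496} (1998).
\bibitem[OS]{OS} S.-j.~Oh and U.~R.~Suh, \emph{Twisted Coxeter elements and folded AR-quivers via Dynkin diagram automorphisms: I}, arXiv preprint (2016).
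\bibitem[Po]{Po} A.~Polishchuk, \emph{Noncommutative proj and coherent algebras}, Math. Res. Lett. \textbf{12} (2005).
\bibitem[SvdK]{SvdK} A.~Samokhin and W.~van der Kallen, \emph{Highest weight category structures on $\mathrm{rep}(B)$ and full exceptional collections on generalized flag varieties over $\Z$}, arXiv preprint (2024).
\bibitem[St]{St} J.~Stembridge, \emph{Minuscule elements of Weyl groups}, J. Algebra \textbf{235} (2001).
\end{thebibliography}

\end{document}
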